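\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\BP}{\mathbb{P}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\tM}{\widetilde{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\area}{area}

\begin{document}
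\title[Limit shape for the moduli of one-dimensional sheaves]{The limit shape of the cohomology of the moduli of one-dimensional sheaves on del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential growth of every Betti number of the moduli space of 1-dimensional sheaves on $\BP^2$, and on any del Pezzo surface of degree at least three, as the curve class tends to infinity. The answer is a Legendre transform built from two periods of the mirror curve. We deduce the growth of the refined BPS invariants at large spin, and that of the Gopakumar--Vafa invariants uniformly in the genus.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Overview and motivation}
Varieties are complex unless we say otherwise, and cohomology has rational coefficients.

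For coprime $d$ and $\chi$, let $M_{d,\chi}$ be the moduli space of stable 1-dimensional sheaves on $\BP^2$ of degree $d$ and Euler characteristic $\chi$. It is smooth and projective of dimension $d^2+1$, and its cohomology is the space of BPS states of local $\BP^2$ in degree $d$. Pi and Shen \cite{PS} found a minimal set of $3d-7$ generators for this ring. Using a Betti number computation of Yuan \cite{Yuan}, they showed that the generators satisfy no relation in $H^{2k}$ for $k\leq d-2$.

Much has been learned since. The low degree cohomology has been studied further in \cite{PSSZ,WY}. For a given $d$, all the Betti numbers can be computed by Bousseau's algorithm \cite{Bou}, or from stable pairs through Zhao's Gopakumar--Vafa/Pandharipande--Thomas correspondence \cite{Z1}. Zhao has also proved the $P=C$ conjecture \cite{Z2}. These results leave open how large $H^{2k}(M_{d,\chi})$ is when $k$ is proportional to $d^2$, which is the case for almost all $k$.

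In physical terms, this asks for the entropy of spinning BPS states. Predictions at fixed genus go back to \cite{KZ}, and the large spin regime has been explored numerically for compact Calabi--Yau 3-folds \cite{HL,AKP}. We are not aware of an earlier formula at large spin for local $\BP^2$.

We begin with the answer for the plane. For $E\geq 3$, put
\begin{gather*}
t(E)=3\log E-\sum_{n\geq 1}\frac{(3n)!}{n\,(n!)^3}E^{-3n},\\
A(E)=\area\{(x,y)\in\BR^2:\ e^x+e^y+e^{-x-y}\leq E\}.
\end{gather*}
These are two periods of the mirror curve of local $\BP^2$; see \cite{GHM}.

\begin{thm}\label{thm0}
As $d\to\infty$, uniformly in $\chi$ and in $0\leq k\leq d^2$, we have
\[
\frac1d\log b_{2k}(M_{d,\chi})=\inf_{E\geq3}\left(t(E)-\sqrt{2A(E)\,\Big|1-\frac{2k}{d^2}\Big|}\,\right)+o(1).
\]
\end{thm}

\subsection{The entropy function}\label{sec0.2}
From now on $S$ is a del Pezzo surface with canonical bundle $\omega$, canonical class $K$, and $K^2\geq3$. We write $d(\beta)=-K\cdot\beta$. Let $M_\beta$ be the moduli space of stable 1-dimensional sheaves with $c_1=\beta$ and $\chi=1$. Stability here means that every proper subsheaf has $\chi\leq0$. The space $M_\beta$ is smooth and projective of dimension $\beta^2+1$, and it is nonempty if $\beta$ is ample. For ample $\beta$ the choice $\chi=1$ is harmless, since the intersection cohomology and its perverse filtration do not depend on $\chi$ \cite{MS,Yuan}.

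By Hille--Perling \cite[Theorem 5.14]{HP}, there are line bundles $(L_i)_{i\in\BZ}$ with $L_{i+n}=L_i\otimes\omega^{-1}$ such that any $n$ consecutive ones form a full strong exceptional collection. Put $e_i=d(c_1(L_i))$. Riemann--Roch gives
\begin{equation}\label{hom}
\dim\Hom(L_i,L_j)=e_j-e_i,\qquad i<j<i+n,
\end{equation}
so the $e_i$ are nondecreasing. After shifting the index and twisting, we may assume that $e_n<e_{n+1}$ and that $L_n$ is ample.

Call a proper subset $I\subsetneq\{1,\dots,n\}$ a \emph{step} if $j\in I$ and $e_i<e_j$ imply $i\in I$. The empty set is a step. Let $r_I$ and $\beta_I$ be the rank and first Chern class of the unique class $\gamma\in K_0(S)$ with $\chi(L_i,\gamma)=1$ for $i\in I$ and $\chi(L_i,\gamma)=0$ for the other $i\in\{1,\dots,n\}$. For $u\in H^2(S,\BR)$ and $z\in\BR^2$, set
\[
s_I=(1-d(\beta_I),\,r_I)\in\BZ^2,\qquad W_u(z)=\sum_I e^{-u\cdot\beta_I}e^{s_I\cdot z}.
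\]
Let $p_N(u)$ be the constant term of $W_u^N$. On the open set $\CU=\{u:\inf W_u<1\}$ we define
\[
A(u)=\area\{W_u\leq1\},\qquad \mu(u)=\sum_{N\geq1}\frac{p_N(u)}{N},\qquad J(u)=u+\mu(u)K.
\]
Thus $J$ is the mirror map. The \emph{entropy function} is
\[
\sigma(\beta,a)=\inf_{u\in\CU}\left(J(u)\cdot\beta-2\sqrt{A(u)\,|a|}\right),\qquad \beta\text{ ample},\quad |a|\leq\beta^2/2.
\]
It satisfies $\sigma(\lambda\beta,\lambda^2a)=\lambda\sigma(\beta,a)$ for $\lambda>0$.

Fix a closed cone in $H^2(S,\BR)$ whose nonzero elements are ample. In the next two theorems $\beta$ is an integral class in this cone and $d=d(\beta)\to\infty$. The error terms are uniform in $\beta$ and in all the indices.

\begin{thm}\label{thm1}
The function $\sigma$ is continuous and nonnegative, and
\[
\log b_{2k}(M_\beta)=\sigma\left(\beta,\ \beta^2/2-k\right)+o(d),\qquad 0\leq k\leq\beta^2.
\]
\end{thm}

The proof has three parts. (i) Tautological generation lets us replace $M_\beta$ by a space of sheaves framed at a point, and compare nearby classes. (ii) Counting subobjects of a skyscraper sheaf in several hearts, we relate the Betti numbers of the framed spaces to areas of closed lattice walks. (iii) We estimate the walks of large area by an isoperimetric argument and transfer the estimate back to sheaves.

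\subsection{Refined BPS and Gopakumar--Vafa invariants}
Let $g=1+(\beta^2-d)/2$ and $D=(\beta^2+d)/2$ be the genus and the dimension of the linear system $|\beta|$. The support map $M_\beta\to|\beta|$ defines a perverse filtration $P$, and the refined BPS invariants are
\[
\Omega^{i,j}_\beta=\dim \mathrm{Gr}^P_iH^{i+j}(M_\beta),\qquad 0\leq i\leq 2g,\quad 0\leq j\leq 2D.
\]
They vanish when $i+j$ is odd, and are invariant under $i\mapsto2g-i$ and under $j\mapsto 2D-j$. The Gopakumar--Vafa invariants of Maulik--Toda \cite{MT} are given by
\begin{equation}\label{GVdef}
\sum_{i,j}(-1)^{j-D}\,\Omega_\beta^{i,j}\,y^{i-g}=\sum_{h=0}^g \mathrm{GV}_{h,\beta}\,(y^{1/2}+y^{-1/2})^{2h}.
\end{equation}

\begin{thm}\label{thm2}\leavevmode
\begin{enumerate}
\item[(a)] For even integers $0\leq i\leq g$ and $0\leq j\leq D$, we have
\[
\log\Omega_\beta^{i,j}=\sigma\left(\beta,\ \beta^2/2-\min(i,j)\right)+o(d).
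\]
For odd $i,j$ in the same range, the right side is an upper bound.
\item[(b)] For every genus $0\leq h\leq g$, we have
\[
\log|\mathrm{GV}_{h,\beta}|=\max_{h\leq\ell\leq g}\left(\sigma(\beta,\ell)+\log\binom{\ell+h}{2h}\right)+o(d).
\]
\end{enumerate}
\end{thm}

By (a), the leading entropy depends only on the larger of the two spins $(g-i)/2$ and $(D-j)/2$. Theorem \ref{thm2} uses the $P=C$ theorem of the preprint \cite{Z2}. Theorems \ref{thm0} and \ref{thm1} do not.

\subsection{Sources of the method}
The identity of part (ii), Theorem \ref{walks}, is a sheaf-theoretic counterpart of work of Gr\"afnitz--Ruddat--Zaslow--Zhou \cite{GRZZ}. They relate the quantum $A$-period to a theta function and to log Gromov--Witten invariants, and they note its interpretation by lattice walks. Mirror potentials of toric del Pezzo surfaces were written as cluster characters in \cite{ABR}. Our wall-crossing lemma adapts to a surface the Hall algebra treatment of quiver Grassmannians in \cite{Nagao,Bri}. Part (iii) combines the Wulff construction (see \cite{DKS}) with the principle of one big jump for stretched exponential tails \cite{Nagaev}.

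\section{Framed sheaves and tautological classes}

\subsection{Choice of a point}\label{sec1.1}

\begin{lem}\label{helix}
For $1\leq i,j\leq n$, the bundle $L_i^{-1}\otimes L_j\otimes\omega^{-1}$ has a nonzero section and no higher cohomology.
\end{lem}

\begin{proof}
If $j<i$, then $i<j+n<i+n$. The claim follows from strong exceptionality, (\ref{hom}), and $e_{j+n}-e_i\geq e_{n+1}-e_n>0$. If $j\geq i$, then $L_i^{-1}\otimes L_j$ has no higher cohomology. We conclude by restricting $L_i^{-1}\otimes L_j\otimes\omega^{-1}$ to a smooth anticanonical curve, where it has positive degree.
\end{proof}

We fix a point $p\in S$ lying on no curve $C$ with $d(C)=1$. We also require $p$ to be outside the base loci of the bundles in Lemma \ref{helix} and of the bundles $L_i^{-1}\otimes L_j$ with $1\leq i,j\leq n$ and $e_i<e_j$. As $-K$ is very ample, $p$ is a reduced point of a finite scheme $Z$ cut out by two anticanonical curves.

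\subsection{Framed moduli spaces}
Let $\tM_\beta$ be the projective scheme over $M_\beta$ parametrizing surjections $\phi:F\to\CO_p$ with $F\in M_\beta$, up to scalars. It is nonempty for ample $\beta$, since the support map is then surjective.

\begin{prop}\label{framed}
If nonempty, $\tM_\beta$ is smooth of pure dimension $\beta^2$. Its cohomology is generated by the pullback of $H^*(M_\beta)$ and one divisor class.
\end{prop}

\begin{proof}
Take $(F,\phi),(F',\phi')\in\tM_\beta$ and put $\CN=\ker\phi$. Subsheaves of $\CN$ have $\chi\leq0$, and quotients of $\CN$ have $\chi\geq0$. In particular $\Hom(F',\CN)=0$. The image $G$ of a nonzero map $\CN\otimes\omega^{-1}\to F'$ would satisfy $\chi(G)\geq d(c_1(G))\geq1$. This forces $G=F'$ and $d(\beta)=1$, contrary to the choice of $p$. So $\Ext^2(F',\CN)=0$ by Serre duality.

Restrict a two-term locally free resolution of the universal sheaf to $p\times M_\beta$. We get a map $V_1\to V_0$ of bundles of equal rank, and $\tM_\beta$ is the zero scheme of a section of $V_1^\vee(1)$ on the bundle of lines in $V_0^\vee$. The cokernel of the derivative of this section is that of
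\[
\phi_*:\Ext^1(F,F)\to\Ext^1(F,\CO_p).
\]
It vanishes because $\Ext^2(F,\CN)=0$, which proves the first claim.

For the second we use the diagonal argument of \cite{ES}. Twist the universal sheaf on $S\times\tM_\beta$ so that it maps onto $\CO_{p\times\tM_\beta}$. The spaces $\Ext^1(F',\CN)$ form a bundle of rank $\beta^2$ on $\tM_\beta\times\tM_\beta$. Its section $F'\to\CO_p\to\CN[1]$ vanishes exactly when $\phi'$ lifts to $F$, that is, on the diagonal. The top Chern class is therefore a positive combination of all the components of the diagonal, and acts invertibly as a correspondence. By Grothendieck--Riemann--Roch, the K\"unneth components of the Chern character of the twisted universal sheaf generate $H^*(\tM_\beta)$.
\end{proof}

We will use the centered Poincar\'e polynomial
\[
c_\beta(q)=q^{-\beta^2/2}\sum_k b_{2k}(\tM_\beta)\,q^k=c_\beta(q^{-1}).
\]

\subsection{Comparison of Betti numbers}
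Write $b_{\leq k}(X)=\sum_{j\leq k}b_{2j}(X)$. Proposition \ref{framed} gives
\begin{equation}\label{easy}
b_{\leq k}(\tM_\beta)\leq(k+1)\,b_{\leq k}(M_\beta).
\end{equation}
For a bound in the other direction we use Beauville's theorem \cite{Beau}: the ring $H^*(M_\beta)$ is generated by the K\"unneth components of the Chern character of a universal sheaf.

Let $\pi(k,m)$ be the number of monomials of weighted degree at most $k$ in variables of degrees $1,\dots,m$. Comparison with the volume of a simplex gives
\begin{equation}\label{pi}
\pi(k,m)\leq\frac{(k+m^2)^m}{(m!)^2}\leq\left(\frac{e^2(k+m^2)}{m^2}\right)^m.
\end{equation}

\begin{prop}\label{compare}
Let $\beta'$ be ample, and let $C_1,\dots,C_m$ be smooth rational curves representing at most $\nu$ distinct classes. Assume $(\beta'+C_1+\dots+C_{i-1})\cdot C_i>0$ for all $i$, and put $\beta=\beta'+\sum C_i$. Then
\[
b_{\leq k}(M_{\beta'})\leq(k+1)\,\pi(k,m)^\nu\, b_{\leq k}(M_\beta).
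\]
If $p\in C_1$, the same holds with $\tM_\beta$ in place of $M_\beta$.
\end{prop}

\begin{proof}
Let $G_i$ be the line bundle of degree $-1$ on $C_i$. Let $F$ be stable with $\chi=1$ and class $\beta'+C_1+\dots+C_{i-1}$. Stability gives
\[
\Hom(F,G_i)=0=\Hom(G_i\otimes\omega^{-1},F),
\]
so $\Ext^1(F,G_i)$ has dimension $c_1(F)\cdot C_i>0$. Every nonsplit extension of $F$ by $G_i$ is stable. Indeed, a subsheaf with $\chi\geq1$ must surject onto $F$ and meet $G_i$ in $0$ or $G_i$.

Iterating, we obtain a tower of projective bundles $Y\to M_{\beta'}$ with hyperplane classes $\xi_1,\dots,\xi_m$, and a morphism $f:Y\to M_\beta$. For some divisor class $\xi_0$, the universal sheaves satisfy
\[
\ch(\CF_{\beta'})=f^*\ch(\CF_\beta)\,e^{\xi_0}-\sum_i\ch(G_i)\,e^{\xi_i}\quad\text{on }S\times Y.
\]
Group the $\xi_i$ according to the class of $C_i$. By Beauville's theorem, $H^*(M_{\beta'})\subset H^*(Y)$ lies in the ring generated by $f^*H^*(M_\beta)$, by $\xi_0$, and by the symmetric polynomials in each group. This gives the first inequality.

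If $p\in C_1$, then $f(Y)$ lies in the image of $\tM_\beta$. So there is a smooth projective $Y'$ surjecting onto $Y$ on which $f$ lifts to $\tM_\beta$. Since $H^*(Y)\to H^*(Y')$ is injective, we get $\dim f^*H^{2j}(M_\beta)\leq b_{2j}(\tM_\beta)$.
\end{proof}

\section{Subobjects of a point}

\subsection{Overview}
A \emph{walk} is a sequence of steps $(I_1,\dots,I_N)$, and its \emph{class} is $\sum\beta_{I_i}$. It is \emph{closed} if $\sum s_{I_i}=0$, and then its signed area is
\[
\area(I_1,\dots,I_N)=\frac12\sum_{i<j}\det(s_{I_i},s_{I_j}).
\]
A closed walk of class $\beta$ has length $d(\beta)$. In this section we prove the following formula.

\begin{thm}\label{walks}
For every $\beta\in H^2(S,\BZ)$ with $N=d(\beta)>0$,
\[
\sum_{\substack{\text{closed walks}\\ \text{of class }\beta}}q^{\area}=[Q^\beta]\Big(1+\sum_{\gamma>0}c_\gamma(q)\,Q^\gamma\Big)^N,
\]
where $\gamma$ runs over the nonzero effective classes.
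\end{thm}

\begin{cor}\label{span}
The monoid generated by the $s_I$ is a subgroup of finite index in $\BZ^2$. In particular, $W_u$ is proper and strictly convex.
\end{cor}

\begin{proof}
For ample $\beta$ the polynomial $c_\beta$ contains $q^{\beta^2/2}$, so some closed walk has nonzero area. Its steps positively span $\BR^2$.
\end{proof}

We prove the theorem by counting points. Spread out $S$, the $L_i$, $p$, $Z$, and the finitely many $\tM_\gamma$ with $d(\gamma)\leq N$ over a finitely generated ring, preserving the properties established so far. Until the end of Section \ref{sec2.3} we work over a finite field $\Bbbk$ with $q$ elements to which this ring maps.

\subsection{A wall-crossing identity}
Let $\Gamma=\BZ\oplus\mathrm{Pic}(S)$, and let $[E]=(\rk E,c_1(E))\in\Gamma$ for $E\in D^b(S)$. Consider the algebra generated by $w$ and $x^\gamma$, $\gamma\in\Gamma$, with relations
\[
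x^{(r,\beta)}x^{(r',\beta')}=q^{(r\,d(\beta')-r'd(\beta))/2}\,x^{(r+r',\beta+\beta')},\qquad w\,x^{(r,\beta)}=q^r\,x^{(r,\beta)}w.
\]
Put $X(E)=q^{\chi(E,E)/2}x^{[E]}$. By Riemann--Roch,
\begin{equation}\label{mult}
X(E_1)X(E_2)=q^{-\chi(E_2,E_1)}X(E_1\oplus E_2).
\end{equation}
If $\CA$ is the heart of a bounded t-structure and $\CO_p\in\CA$, we set
\[
\Theta(\CA)=\sum_{F\subsetneq\CO_p}X(F)\,w,
\]
summing over the proper subobjects in $\CA$, zero included.

\begin{lem}\label{tilt}
Let $(\CT,\CP)$ be a torsion pair in $\CA$ with $\CO_p\in\CT$, and let $\CA'=\langle\CP[1],\CT\rangle$ be the tilted heart. Assume the following.
\begin{enumerate}
\item[(a)] The objects of $\CP$ and the subobjects of $\CO_p$ in $\CA$ have classes in a strictly convex closed cone. There are finitely many in each class, and $[P]\neq0$ for $0\neq P\in\CP$.
\item[(b)] $\Ext^i(F,P)=0$ for $i\geq2$, $F\subsetneq\CO_p$ in $\CA$, and $P\in\CP$.
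\item[(c)] For $T\in\CT$ and $P\in\CP$, we have $\Hom(T\otimes\omega^{-1},P[j])=0$ for $j\leq0$, and $\Hom(T\otimes\omega,P[-1])=0$.
\end{enumerate}
Then $\Theta(\CA')=\mathsf P\,\Theta(\CA)\,\mathsf P^{-1}$ in the completion along the cone, where
\[
\mathsf P=\sum_{P\in\CP}\frac{X(P)}{|\Aut P|}.
\]
\end{lem}

\begin{proof}
Let $T\in\CT$ and $P\in\CP$. By (c) and Serre duality, $\Ext^{\geq2}(P,T)=0$. We claim that any nonzero map $T\to\CO_p$ induces a surjection
\begin{equation}\label{surj}
\Ext^1(P,T)\twoheadrightarrow\Ext^1(P,\CO_p).
\end{equation}
Put $T'=T\otimes\omega^{-1}$. Dually, we must show that nonzero maps $T'\to\CO_p$ and $\CO_p\to P[1]$ have nonzero composite. By adjunction the first map factors through a split surjection $T'\otimes^L\CO_Z\to\CO_p$. So it suffices that
\[
\Hom(T'\otimes^L\CO_Z,P[1])\to\Hom(T',P[1])
\]
be injective. Its kernel is a quotient of $\Hom(T'\otimes^L I_Z,P)$. This group vanishes by (c), by $\Hom(T,P)=0$, and by the Koszul triangle
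\[
T\otimes\omega\to T^{\oplus2}\to T'\otimes^LI_Z.
\]
This proves (\ref{surj}).

Let $\Sigma$ be the sum of $X(F)/|\Aut(F,\phi)|$ over the isomorphism classes of maps $\phi:F\to\CO_p$ in $\CA$ with $\ker\phi\in\CP$. We evaluate $\Sigma$ in two ways.

First, sort by the image $F''$ of $\phi$. The maps with kernel isomorphic to $P$ have total mass
\[
\frac{|\Ext^1(F'',P)|}{|\Hom(F'',P)|\,|\Aut P|}.
\]
By (b) and (\ref{mult}), a proper subobject $F''$ contributes $\mathsf P\,X(F'')$. For $F''=\CO_p$ we have $\Hom(\CO_p,P)=0$ and
\[
\dim\Ext^1(\CO_p,P)=\dim\Hom(P,\CO_p)-\rk P,\qquad X(P\oplus\CO_p)=q^{\rk P}X(P).
\]
Therefore
\begin{equation}\label{first}
\Sigma=\mathsf P\,\Theta(\CA)\,w^{-1}+\mathsf R,\qquad \mathsf R=\sum_{P\in\CP}\frac{|\Hom(P,\CO_p)|}{|\Aut P|}X(P).
\end{equation}

Second, sort by the restriction $\phi'$ of $\phi$ to the torsion part $T$ of $F$, and put $P=F/T$. We have $\ker\phi\in\CP$ if and only if $\ker\phi'\in\CP$. The pairs $(T,\phi')$ with $T\in\CT$ and $\ker\phi'\in\CP$ are exactly the subobjects of $\CO_p$ in $\CA'$. The map $\phi'$ extends to $F$ when the extension class dies in $\Ext^1(P,\CO_p)$, and its extensions then form a torsor under $\Hom(P,\CO_p)$. Hence $T=0$ contributes $\mathsf R$. By (\ref{surj}), a subobject $T\neq0$ contributes
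\[
\sum_{P\in\CP}\frac{q^{\rk P-\chi(P,T)}}{|\Aut P|}X(T\oplus P)=X(T)\,w\,\mathsf P\,w^{-1}.
\]
Since $X(\CO_p)=X(0)=1$, summing over nonzero subobjects is the same as summing over proper ones. So $\Sigma=\Theta(\CA')\,\mathsf P\,w^{-1}+\mathsf R$, and we compare with (\ref{first}).
\end{proof}

\subsection{From modules to sheaves}\label{sec2.3}
We now connect a heart in which $\Theta$ is a finite sum to one in which it counts framed sheaves. We write $\CH^j$ for the usual cohomology sheaves.

\subsubsection*{Step 1: The module category}
Put $\CG=L_1\oplus\dots\oplus L_n$. Let $\CB$ be the heart that $R\Hom(\CG,-)$ identifies with finite dimensional $\mathrm{End}(\CG)$-modules. Its objects have finite resolutions by sums of the $L_i$. So they have $\CH^{>0}=0$, and $\CH^0$ is right exact on $\CB$. By Lemma \ref{helix} we have $\CG\otimes\omega^{-1}\in\CB$, so tensoring with $\omega^{-1}$ preserves $D^{\leq0}_\CB$.

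The module $\CO_p$ has dimension vector $(1,\dots,1)$. By (\ref{hom}) and the choice of $p$, its proper submodules $F_I$ are indexed by the steps $I$, and $[F_I]=(r_I,\beta_I)$. The minimal resolution of $F_I$ involves only the $L_i$ with $i\in I$. Thus $R\Hom(F_I,\CO_p/F_I)=0$, and $\chi(F_I,F_I)=\chi(F_I,\CO_p)=r_I$. We obtain
\[
\Theta(\CB)=\sum_I q^{r_I/2}x^{(r_I,\beta_I)}w.
\]

Let $\mathrm{tr}_\beta$ denote the coefficient of $x^{(0,\beta)}w^N$, where $N=d(\beta)$. This monomial is central, so $\mathrm{tr}_\beta$ is invariant under conjugation. The commutation relations give
\begin{equation}\label{trace}
\mathrm{tr}_\beta\big(\Theta(\CB)^N\big)=\sum_{\text{closed walks of class }\beta}q^{\area}.
\end{equation}

By the choice of $p$, every nonzero map $L_j\otimes\omega^{-1}\to\CO_p$ is surjective in $\CB$. Hence $\Hom(\CG\otimes\omega^{-1},F_I[j])=0$ for $j\leq0$. The same then holds with $\CG$ replaced by any $E\in\CB$. By Serre duality,
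\begin{equation}\label{pd}
\Ext^{\geq2}(F_I,E)=0\qquad\text{for all }E\in\CB.
\end{equation}

\subsubsection*{Step 2: The first tilt}
Let $\CT\subset\CB$ be the torsion class of objects whose $\CH^0$ is a torsion sheaf, and put $\CP=\CT^\perp$. We check the hypotheses of Lemma \ref{tilt}. Condition (b) follows from (\ref{pd}).

Every skyscraper $\CO_x$ lies in $\CT$. So $\Ext^{\geq2}(P,\CO_x)=0$ for $P\in\CP$ by Serre duality, and the same holds for $F_I$ by (\ref{pd}). Locally these objects are two-term complexes of vector bundles in degrees $-1$ and $0$. They therefore satisfy
\begin{equation}\label{amp}
\CH^{<-1}=0,\qquad \CH^{-1}\text{ is torsion free}.
\end{equation}
For $T\in\CT$ this gives
\[
\Hom(T\otimes\omega,P[-1])=\Hom(\CH^0(T)\otimes\omega,\CH^{-1}(P))=0.
\]
Also $T\otimes\omega^{-1}$ lies in $D^{\leq0}_\CB$, and its zeroth cohomology with respect to $\CB$ lies in $\CT$. This proves (c).

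For (a), identify $\Gamma$ with the lattice of dimension vectors $(v_i)$ modulo $(1,\dots,1)$. Join $i$ and $j$ by an edge if $e_i\neq e_j$. The $e_i$ are not all equal, since $D^b(S)$ is not semisimple, so this graph is connected. The inequalities $v_i\geq v_j$ for $e_i<e_j$ thus define a strictly convex cone. It contains the classes $[F_I]$.

A nonzero $P\in\CP$ has a nonzero map to a sufficiently ample line bundle, and the kernel in $\CB$ is again in $\CP$. So $P$ is an iterated extension of nonzero submodules $U=(U_i)$ of line bundles. A nonzero map $L_i\to L_j$ induces an injection $U_j\to U_i$, so $[U]$ lies in the cone. As $\Bbbk$ is finite, (a) will follow from
\begin{equation}\label{bound}
\dim U_1\leq(3nC)^2,\qquad\text{where } C=\max_{i,j}|\dim U_i-\dim U_j|.
\end{equation}

To prove this, choose a spanning tree and a nonzero morphism along each of its edges. Trivialize the line bundles at the generic point so that these morphisms become $1$. Then the $U_i$ are subspaces of $\Bbbk(S)$, and each nonzero morphism $L_i\to L_j$ is a rational function $f$ with $fU_j\subset U_i$. For the metric $\dim (V+V')/(V\cap V')$ on subspaces, each $U_i$ is within $nC$ of $U_1$. Hence $fU_1$ is within $3nC$ of $U_1$.

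The values of these functions at a general geometric point $x$ determine the module $\CO_x$, and so determine $x$. Two of them, $f_1$ and $f_2$, are therefore algebraically independent. The $\Bbbk[f_1,f_2]$-module generated by $U_1$ is torsion free, so it embeds in a free module. Choose a monomial order, and let $\Lambda$ be the set of leading monomials of $U_1$. Then
\[
|\Lambda|=\dim U_1,\qquad |f_1\Lambda\setminus\Lambda|\leq3nC,\qquad |f_2\Lambda\setminus\Lambda|\leq3nC.
\]
So $\Lambda$ meets at most $3nC$ rows and at most $3nC$ columns of monomials, which proves (\ref{bound}).

By Lemma \ref{tilt}, we may replace $\CB$ in (\ref{trace}) by its tilt $\CB'$.

\subsubsection*{Step 3: Discarding negative ranks}
A subobject $F$ of $\CO_p$ in $\CB'$ lies in $\CT$, and is an extension of a submodule of $\CO_p$ by an object of $\CP$. So $F$ satisfies (\ref{amp}). It follows that $\rk F\leq0$, with equality exactly when $F$ is a torsion sheaf. Only the rank zero terms of $\Theta(\CB')$ can therefore contribute to $\mathrm{tr}_\beta(\Theta(\CB')^N)$.

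Let $\CT_1\subset\mathrm{Coh}(S)$ be the torsion class of torsion sheaves $F$ with $\Ext^1(\CG,F)=0$. These are the torsion sheaves that lie in $\CB$, and $\CT_1\otimes\omega^{-1}\subset\CT_1$. Let $\CA_1=\langle\CT_1^\perp[1],\CT_1\rangle$ be the corresponding tilt of $\mathrm{Coh}(S)$. We claim that the rank zero part of $\Theta(\CB')$ is $\Theta(\CA_1)$.

Indeed, let $F\in\CT_1$, and let $F\to\CO_p$ be a nonzero map with kernel sheaf $\CN$. It is injective in $\CB'$ if and only if
\[
\Hom(E,\CN)=\Hom(\CH^0(E),\CN)=0
\]
for all $E\in D^{\leq0}_\CB$ with $\CH^0(E)$ torsion. Since $S$ is a surface, $\Hom(\CG,E[1])=0$ surjects onto $\Ext^1(\CG,\CH^0(E))$. So the sheaves $\CH^0(E)$ that occur are precisely those of $\CT_1$. The condition is therefore $\CN\in\CT_1^\perp$, which is injectivity in $\CA_1$.

\subsubsection*{Step 4: The second tilt}
Let $\CT_0$ be the class of torsion sheaves all of whose nonzero quotients have $\chi>0$, and put $\CA_0=\langle\CT_0^\perp[1],\CT_0\rangle$. A nonzero subobject of $\CO_p$ in $\CA_0$ is a surjection $F\to\CO_p$ with $F\in\CT_0$, such that all subsheaves of the kernel have $\chi\leq0$. This means that $\chi(F)=1$ and that $F$ is either $\CO_p$ or a stable 1-dimensional sheaf. Thus
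\begin{equation}\label{top}
\Theta(\CA_0)=\Big(1+\sum_{\gamma>0}q^{-\gamma^2/2}\,|\tM_\gamma(\Bbbk)|\,x^{(0,\gamma)}\Big)w.
\end{equation}

For $0\neq F\in\CT_1$ we have $\chi(F)=h^0(F\otimes L_n^{-1})+c_1(L_n)\cdot c_1(F)>0$. Hence $\CT_1\subset\CT_0$, and $\CA_1$ is the tilt of $\CA_0$ at the torsion pair
\[
\CT=\{E\in\CA_0:\CH^0(E)\in\CT_1\},\qquad \CP=\CT_0\cap\CT_1^\perp.
\]
We check the hypotheses of Lemma \ref{tilt} again. Sheaves in $\CP$ are pure with positive Harder--Narasimhan slopes. For fixed $c_1$ these slopes are bounded above, because semistable sheaves of bounded degree and large slope lie in $\CT_1$. This gives (a) for the effective cone. If $P\in\CP$ and $F\in M_\gamma$, the image of a nonzero map $P\otimes\omega^{-1}\to F$ would have $\chi\geq2$. This is impossible, so (b) holds. Condition (c) follows from $\CT_1\otimes\omega^{-1}\subset\CT_1$.

All classes here have rank zero, so the conjugation is trivial and $\Theta(\CA_1)=\Theta(\CA_0)$. By (\ref{trace}) and (\ref{top}), Theorem \ref{walks} holds with $q^{-\gamma^2/2}|\tM_\gamma(\Bbbk)|$ in place of $c_\gamma(q)$. Inductively in $d(\gamma)$, these identities express $|\tM_\gamma(\Bbbk)|$ as a Laurent polynomial in $q^{1/2}$ independent of $\Bbbk$. As $\tM_\gamma$ is smooth and projective, the Weil conjectures identify it with $q^{\gamma^2/2}c_\gamma(q)$. Theorem \ref{walks} is proved. \qed

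\subsection{An example: the plane}\label{plane}
Take $(L_1,L_2,L_3)=(\CO,\CO(1),\CO(2))$, and let $H$ be the class of a line. The three steps have
\[
(r_I,\beta_I)=(0,0),\ (1,0),\ (-1,H),\qquad s_I=(1,0),\ (1,1),\ (-2,-1).
\]
The six closed walks of length three have area $\pm\frac12$, which agrees with $\tM_H=\BP^1$.

For $u=(3\log E)H$, an area preserving affine change of variables turns $W_u$ into $(e^x+e^y+e^{-x-y})/E$. Hence $\CU=\{E>3\}$, $A(u)=A(E)$, and $J(u)=t(E)H$. So Theorem \ref{thm0} follows from Theorem \ref{thm1} and $\chi$-independence.

\section{Large deviations}

\subsection{Walks of large area}
Let $\rho(u)=\min W_u$, and give the step $I$ the weight $e^{-u\cdot\beta_I}$. The weight of a walk is the product of the weights of its steps. For $u\in\CU$, let $G_u(a)$ be the total weight of the closed walks of area at least $a$. It is finite because $p_N(u)\leq\rho(u)^N$.

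\begin{prop}\label{wulff}
As $a\to\infty$, we have $\log G_u(a)=-2\sqrt{A(u)\,a}+o(\sqrt a)$.
\end{prop}

\begin{proof}
Multiplying each weight by $e^{s_I\cdot z_0}$ translates $W_u$ and leaves $G_u$ unchanged. So we may assume that the minimum of $W_u$ is at the origin. Put $\Delta=\{W_u\leq1\}$ and $\psi(y)=\max_{z\in\Delta}y\cdot z\geq0$.

Wulff's isoperimetric inequality says that a closed polygon with edge vectors $y_i$ and signed area $a\geq0$ satisfies
\begin{equation}\label{iso}
\sum_i\psi(y_i)\geq2\sqrt{A(u)\,a}.
\end{equation}
For a polygon with self-intersections, apply the usual inequality to the regions of winding number at least $j$, for $j\geq1$, and add. The constant is approached by convex polygons approximating a rotated copy of $\Delta$.

For the upper bound, walks with more than $C\sqrt a$ steps have total weight $O(\rho(u)^{C\sqrt a})$, which is negligible for large $C$. Cut any shorter closed walk into $\ell$ pieces of nearly equal length. For large $a$, replacing the walk by the polygon through the cut points changes its area by $O(C^2a/\ell)$. The walks of a given length and displacement $y$ have total weight at most $e^{-\psi(y)}$, because $W_u\leq1$ on $\Delta$. For fixed $\ell$, the number of possible lengths and polygons is polynomial in $a$. We apply (\ref{iso}) and let $\ell\to\infty$.

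For the lower bound, choose a convex polygon of signed area greater than $1$ with $\sum\psi(y_i)<2\sqrt{A(u)}+\epsilon$. Take $z_i\in\partial\Delta$ with $\psi(y_i)=y_i\cdot z_i$. The weights multiplied by $e^{s_I\cdot z_i}$ form a probability distribution on the steps. Its mean $\nabla W_u(z_i)$ equals $y_i/\lambda_i$ for some $\lambda_i>0$. By the law of large numbers, with probability tending to $1$ a walk of $\lfloor\lambda_i\sqrt a\rfloor$ such steps follows the segment from $0$ to $\sqrt a\,y_i$ to within $o(\sqrt a)$. The original weight of these walks is at least $\exp(-\sqrt a\,\psi(y_i)-o(\sqrt a))$. Concatenate them, and close up with $o(\sqrt a)$ further steps using Corollary \ref{span}. For large $a$ the resulting walks have area at least $a$.
\end{proof}

\subsection{The mirror map}

\begin{lem}\label{mirror}
The map $J$ is an open embedding on $\CU$, and extends to a proper continuous map on $\overline\CU=\{\rho\leq1\}$. If $\rho(u)=1$, then for some $c>0$ and all small $\tau>0$,
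\[
J(u-\tau K)=J(u)+O(\tau\log(1/\tau)),\qquad A(u-\tau K)\geq c\tau.
\]
\end{lem}

\begin{proof}
From the definitions,
\[
W_{u-\tau K}(z)=e^{-\tau}W_u(z+(\tau,0)),\qquad p_N(u-\tau K)=e^{-N\tau}p_N(u).
\]
The first formula gives the estimate for $A$. The number $p_N(u)/\rho(u)^N$ is the return probability of a genuinely two-dimensional lattice walk, so it is $O(1/N)$ locally uniformly in $u$. This gives the continuity of $\mu$ on $\overline\CU$ and the estimate for $J$.

Each line parallel to $K$ meets $\overline\CU$ in a ray $\{u-\tau K:\tau\geq0\}$, whose endpoint $u$ depends continuously on the line. The map $J$ preserves the line, and is given on it by $\tau\mapsto\tau-\mu(u-\tau K)$. This function has derivative at least $1$, and the remaining claims follow.
\end{proof}

Put $\CK=J(\CU)$, and define a smooth function $\kappa$ on $\CK$ by $\kappa(J(u))=2\sqrt{A(u)}$.

\subsection{From walks to sheaves}
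Let $c_\beta(\geq a)$ be the sum of the coefficients of $q^{a'}$ in $c_\beta(q)$ over $a'\geq a$. Set
\[
B_J(a)=\sum_{\beta>0}e^{-J\cdot\beta}\,c_\beta(\geq a).
\]

\begin{prop}\label{tail}
For $J\in\CK$ and $a\to\infty$, we have
\[
\log B_J(a)=-\kappa(J)\sqrt a+o(\sqrt a).
\]
\end{prop}

\begin{proof}
Write $J=J(u)$, and consider the series in commuting variables
\[
\vartheta(w,q)=w\Big(1+\sum_{\beta>0}c_\beta(q)\,e^{-u\cdot\beta}\,w^{-d(\beta)}\Big).
\]
Its coefficients are nonnegative. By Theorem \ref{walks}, $[w^0]\vartheta^N$ is the weighted sum of $q^{\area}$ over the closed walks of length $N$.

Let $w(E)$ be the compositional inverse of $\vartheta(w,1)$ at infinity. Lagrange inversion gives
\begin{equation}\label{lagrange}
\sum_{N\geq0}E^{-N-1}\,[w^k]\,\vartheta(w,1)^N=w(E)^{-k-1}w'(E),\qquad k\geq0.
\end{equation}
For $k=0$ this says
\[
\log w(E)=\log E-\sum_{N\geq1}\frac{p_N(u)}{N}E^{-N}.
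\]
So $w(E)$ is holomorphic without zeros for $|E|>\rho(u)$, and (\ref{lagrange}) converges there. Moreover $w(1)=e^{-\mu(u)}$, and $w'(E)>0$ for $E\geq1$.

\emph{Upper bound.} In $\vartheta^{N+1}=\vartheta\cdot\vartheta^N$, keep the terms where the first factor has class $\beta>0$ and $q$-exponent at least $a$, and the second has nonnegative $q$-exponent. By the symmetry $q\leftrightarrow q^{-1}$, the latter condition retains at least half of the weight. Using (\ref{lagrange}) with $E=1$ and $k=d(\beta)-1$, we get
\begin{equation}\label{upper}
G_u(a)\geq\frac{w'(1)}2\sum_{\beta>0} c_\beta(\geq a)\,e^{-u\cdot\beta}\,w(1)^{-d(\beta)}=\frac{w'(1)}2B_J(a)
\end{equation}
for all real $a$. Proposition \ref{wulff} now gives the upper bound.

\emph{Lower bound.} Letting $a\to-\infty$ in (\ref{upper}) shows that $\vartheta(w,1)$ converges for $w\geq w(1)$. The identity $\vartheta(w(E),1)=E$ therefore continues from large $E$ down to $E=1$. So $\vartheta(w(1),q)$ is the generating function of a random variable $X$, with
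\[
\mathrm{Prob}(X\geq a)=e^{-\mu(u)}B_J(a),\qquad a>0.
\]
For independent copies $X_i$ of $X$ and any $\tau>0$, we have
\begin{equation}\label{sum}
G_{u-\tau K}(a)\leq\sum_Ne^{-\tau N}\,\mathrm{Prob}(X_1+\dots+X_N\geq a).
\end{equation}

Fix $0<\eta<1/2$ and put $\lambda=\sqrt{1-\eta}+\sqrt\eta>1$. Choose $\kappa_1<\kappa(J)$ with $\lambda\kappa_1>\kappa(J)$, and take $\tau$ so small that $\lambda\kappa_1>2\sqrt{A(u-\tau K)}$. Let
\[
f(x)=\sqrt{\max(x,0)+L}-\sqrt L.
\]
By the upper bound and dominated convergence, we can fix $L$ so large that the expectation of $e^{\kappa_1f(X)}$ is at most $e^{\tau/2}$.

Suppose that $\sum X_i\geq a$ while every $X_i$ is less than $(1-\eta)a$. Concavity of $f$ on $[0,\infty)$ gives
\[
\sum f(X_i)\geq f((1-\eta)a)+f(\eta a)\geq\lambda\sqrt a-2\sqrt L.
\]
Markov's inequality and (\ref{sum}) then yield
\[
G_{u-\tau K}(a)\leq C\,B_J((1-\eta)a)+C\,e^{-\lambda\kappa_1\sqrt a},
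\]
with $C$ independent of $a$. By Proposition \ref{wulff}, the last term is negligible compared with the left side. Hence
\[
\log B_J((1-\eta)a)\geq-2\sqrt{A(u-\tau K)\,a}-o(\sqrt a).
\]
We let $\tau\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Poincar\'e duality gives $b_{\leq k}(\tM_\beta)=c_\beta(\geq\beta^2/2-k)$, and the Hodge index theorem gives $\beta^2\leq d(\beta)^2$. So for each fixed $J\in\CK$, Proposition \ref{tail} implies
\begin{equation}\label{ub}
\log b_{\leq k}(\tM_\beta)\leq J\cdot\beta-\kappa(J)\sqrt{\beta^2/2-k}+o(d(\beta)),\qquad 0\leq k\leq\beta^2/2.
\end{equation}
Take $k=0$ and let $\beta$ run through the multiples of an ample class. By continuity we obtain
\begin{equation}\label{coercive}
J\cdot\alpha\geq\kappa(J)\sqrt{\alpha^2/2}\qquad\text{for every real nef class }\alpha.
\end{equation}
In particular $\sigma\geq0$.

\begin{lem}\label{attained}
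Let $\alpha$ be a real ample class and $0<a<\alpha^2/2$. The infimum defining $\sigma(\alpha,a)$ is attained at some $J\in\CK$. At this point the derivative of $\kappa$ in a direction $y$ is $y\cdot\alpha/\sqrt a$.
\end{lem}

\begin{proof}
By (\ref{coercive}), every $J\in\CK$ is nonnegative on the nef cone, and
\[
J\cdot\alpha-\kappa(J)\sqrt a\geq\left(1-\sqrt{2a/\alpha^2}\right)J\cdot\alpha\geq c\,\|J\|
\]
for some $c>0$. By the properness in Lemma \ref{mirror}, the minimum is attained on $\overline\CU$. It is not attained on the boundary. Indeed, moving from there by $-\tau K$ changes the first term by $O(\tau\log(1/\tau))$, and lowers the second by at least a constant times $\sqrt\tau$.
\end{proof}

Now take a sequence of pairs $(\beta,k)$ with $0\leq k\leq(\beta^2+1)/2$ such that
\[
d=d(\beta)\to\infty,\qquad \beta/d\to\alpha\ \text{ ample},\qquad(\beta^2/2-k)/d^2\to a\in[0,\alpha^2/2].
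\]
We claim that
\begin{equation}\label{limit}
d^{-1}\log b_{\leq k}(M_\beta)\to\sigma(\alpha,a).
\end{equation}

\subsubsection*{Step 1: The upper bound}
Choose a smooth rational curve $C$ through $p$. Proposition \ref{compare} gives $b_{\leq k}(M_\beta)\leq(k+1)^2\,b_{\leq k}(\tM_{\beta+C})$. We apply (\ref{ub}), pass to the limit, and take the infimum over $J$.

\subsubsection*{Step 2: The lower bound for $0<a<\alpha^2/2$}
Take $J$ from Lemma \ref{attained}. Fix a small $\epsilon>0$ and put $a'=(1-\epsilon)^2ad^2$.

For a vector $y$ and $\delta,\theta>0$ with $\theta$ small, the classes $\beta'$ with $y\cdot\beta'\geq(y\cdot\alpha/\sqrt a+\delta)\sqrt{a'}$ contribute to $B_J(a')$ at most
\[
e^{-\theta(y\cdot\alpha/\sqrt a+\delta)\sqrt{a'}}B_{J-\theta y}(a')=\exp\left(-\big(\kappa(J)+\theta\delta+O(\theta^2)\big)\sqrt{a'}+o(d)\right).
\]
For small $\theta$ this is negligible compared with $B_J(a')$. Let $y$ run through a basis and its negative. We find that $B_J(a')$ is dominated by the classes $\beta'=((1-\epsilon)\alpha+o(1))d$. There are polynomially many of these, so one of them satisfies
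\[
\log c_{\beta'}(\geq a')\geq J\cdot\beta'-\kappa(J)\sqrt{a'}-o(d)=(1-\epsilon)\,\sigma(\alpha,a)\,d-o(d).
\]
For large $d$ we have $\beta'^2/2-a'\leq k$. So (\ref{easy}) gives
\[
c_{\beta'}(\geq a')\leq(k+1)\,b_{\leq k}(M_{\beta'}).
\]

The class $\beta-\beta'=(\epsilon\alpha+o(1))d$ is ample, hence effective. The effective monoid of $S$ is generated by finitely many smooth rational curves: the $(-1)$-curves if $K^2\leq7$ \cite{BP}, and the toric divisors otherwise. So $\beta-\beta'$ is a sum of $m\leq2\epsilon d$ of these curves. If $\epsilon$ is small, all the intermediate classes are ample. Proposition \ref{compare} and (\ref{pi}) give
\[
\log b_{\leq k}(M_{\beta'})\leq\log b_{\leq k}(M_\beta)+O(\epsilon\log(1/\epsilon))\,d+o(d).
\]
Letting $\epsilon\to0$ proves (\ref{limit}) in this case.

\subsubsection*{Step 3: The endpoints}
The function $s\mapsto\inf_J(J\cdot\alpha-\kappa(J)s)$ is concave and finite for $s\leq\sqrt{\alpha^2/2}$, so it is continuous at $s=0$. Since $b_{\leq k}$ increases with $k$, Step 2 gives the lower bound for $a=0$. For $a=\alpha^2/2$, note that Beauville's theorem provides at most $n$ generators in each degree. Hence $\log b_{\leq k}(M_\beta)=O(\sqrt k)$. By Step 2 and monotonicity in $a$, this forces $\sigma(\alpha,\alpha^2/2)=0$, and (\ref{limit}) follows.

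\medskip
Since (\ref{limit}) holds for every such sequence, a diagonal argument shows that $\sigma$ is continuous, and compactness makes the convergence uniform. Hard Lefschetz gives $b_{2k}\leq b_{\leq k}\leq(k+1)b_{2k}$ for $k\leq(\beta^2+1)/2$. Poincar\'e duality covers the remaining $k$. \qed

\section{Refined invariants and further discussions}

\subsection{Proof of Theorem \ref{thm2}}
We use two facts. First, the hard Lefschetz theorems for the support map and for its base give
\begin{equation}\label{HL}
\Omega_\beta^{i-2,j}\leq\Omega_\beta^{i,j}\quad(i\leq g),\qquad\Omega_\beta^{i,j-2}\leq\Omega_\beta^{i,j}\quad(j\leq D).
\end{equation}
Second, for $s\geq0$ and $\gamma\in H^{2l}(S)$ there are normalized tautological classes $c_s(\gamma)\in H^{2(s+l-1)}(M_\beta)$, linear in $\gamma$. The $P=C$ theorem \cite[Theorem 1.2]{Z2} states that, for ample $\beta$, the space $P_iH^*(M_\beta)$ is spanned by the monomials $\prod c_{s_\nu}(\gamma_\nu)$ with $\sum s_\nu\leq i$.

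Thus $\bigoplus\mathrm{Gr}^P_iH^{i+j}(M_\beta)$ is a bigraded algebra. For each $s\geq 0$ it has at most $n$ generators of bidegree $(s,s')$, and these satisfy $s'\geq0$ and $|s-s'|\leq2$.

A nonzero monomial in these generators has degree $O(d^2)$. Remove from it all factors with $s\leq\sqrt d$. If necessary, remove one more factor so that the remaining first degree is even. There are $e^{O(\sqrt d\log d)}$ possibilities for the removed part, and at most $O(d^{3/2})$ factors remain. So for some integer $R=O(d^{3/2})$ and all $i,j$,
\begin{equation}\label{diagonal}
\Omega_\beta^{i,j}\leq e^{o(d)}\max\left\{\Omega_\beta^{i',j'}:\ i'\leq i,\ j'\leq j,\ i',j'\text{ even},\ |i'-j'|\leq R\right\}.
\end{equation}

In (\ref{diagonal}) we have $\Omega_\beta^{i',j'}\leq b_{i'+j'}(M_\beta)$ and $(i'+j')/2\leq\min(i,j)+R$. Theorem \ref{thm1} then gives the upper bound in (a), for both parities.

For the lower bound, let $i,j$ be even and put $k=\min(i,j)-R$. If $k<0$, it is enough that $\Omega^{i,j}_\beta\geq\Omega_\beta^{0,0}\geq1$. Otherwise, write $b_{2k}(M_\beta)$ as a sum of refined invariants and apply (\ref{diagonal}) to each one. We get $b_{2k}(M_\beta)\leq e^{o(d)}\Omega_\beta^{i',j'}$ for some even $i',j'\leq\min(i,j)$. By (\ref{HL}), $\Omega_\beta^{i',j'}\leq\Omega_\beta^{i,j}$. Part (a) now follows from Theorem \ref{thm1} and the continuity of $\sigma$.

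For (b), put $N_\ell=\sum_j\Omega_\beta^{g-\ell,j}$. Substitute $y=-q$ in (\ref{GVdef}), and expand $q^\ell+q^{-\ell}$ in powers of $q-2+q^{-1}$. This gives
\[
(-1)^{\beta^2+1+h}\,\mathrm{GV}_{h,\beta}=\sum_{\ell=h}^g\frac{2\ell}{\ell+h}\binom{\ell+h}{2h}N_\ell,
\]
where the fraction is read as $1$ if $\ell=h=0$. The fraction lies between $1$ and $2$, and the sum has $O(d^2)$ nonnegative terms. By (a), we have $\log N_\ell\leq\sigma(\beta,\ell)+o(d)$, with equality when $g-\ell$ is even. If $g-\ell$ is odd, replacing $\ell$ by $\ell+1$ changes $\sigma$ by $o(d)$ and does not decrease the binomial coefficient. This proves (b). \qed

\subsection{Further discussions}
The two extremes of Theorem \ref{thm0} can be compared with earlier work. In the middle degree the growth rate is $t(3)\approx2.9076$. This is the value of the K\"ahler parameter at the conifold point, which governs the fixed genus predictions of \cite{KZ}.

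At the other end, as $E\to\infty$ the region defining $A(E)$ approaches a triangle, with an area of $\pi^2/6$ removed at each corner. So $A=t^2/2-\pi^2/2+o(1)$. Substituting this in the infimum gives the rate $\pi\sqrt{2k}/d$ for small $k/d^2$. This is the growth of a free algebra with three generators in each degree, in agreement with the generators of \cite{PS}.

Our estimates do not determine the subexponential factors. We also leave open the lower bound for odd $i,j$ in Theorem \ref{thm2}(a), and the del Pezzo surfaces of degrees $1$ and $2$, where the line bundles of Section \ref{sec0.2} do not exist.

\end{document}
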